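\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\tOm}{\tilde\Omega}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Rainbow Hamilton decompositions in globally bounded colourings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An edge-colouring is \emph{$g$-bounded} if no colour is used more than $g$ times. For every $\beta>0$ and all large $n$ we prove the following.
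\begin{itemize}
\item[(i)] Every $n\times n$ array in which each symbol appears at most $(1-\beta)n$ times has a decomposition into full transversals.
\item[(ii)] If $n$ is odd, every $(1-\beta)\frac n2$-bounded colouring of $K_n$ has a decomposition into rainbow Hamilton cycles.
\end{itemize}
Both statements follow from a theorem on dense regular digraphs with a spectral gap, and both bounds are asymptotically best possible. Kim, K\"uhn, Kupavskii and Osthus obtained approximate decompositions under an additional local condition on the colouring. Without such a condition, even a single transversal or cycle was known to exist only for much smaller colour classes. In particular, (i) answers a question of Pokrovskiy and Sudakov.
\end{abstract}
\maketitle

\section{Introduction and our results}

\subsection{Transversals in arrays}
A \emph{transversal} of an $n\times n$ array is a set of cells with no repeated row, column or symbol. It is \emph{full} if it has $n$ cells. If we view the array as an edge-colouring of $K_{n,n}$, then transversals are matchings which are \emph{rainbow}, meaning that their edges have distinct colours. A colouring is \emph{$g$-bounded} if each colour is used at most $g$ times, and \emph{locally $\ell$-bounded} if each colour is used at most $\ell$ times at each vertex.

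How large can $g$ be if every $g$-bounded array is to have a full transversal? Erd\H os and Spencer~\cite{ES} showed that $g=(n-1)/16$ suffices, and the constant was raised to $27/256$ in~\cite{BFPS}. When $n$ is a power of two, Alon, Spencer and Tetali~\cite{AST} found a decomposition into full transversals for $g=cn$, with a very small $c>0$. In the other direction, Pokrovskiy and Sudakov~\cite{PS} showed that $g=n-\frac1{85}\ln n$ is too large. They asked for the best constant and suggested that it is $1$.

Two kinds of result were known near this bound. Kim, K\"uhn, Kupavskii and Osthus~\cite{KKKO} found $(1-o(1))n$ disjoint full transversals in $(1-o(1))n$-bounded arrays which are also locally $o(n/\log^2n)$-bounded. Montgomery, Pokrovskiy and Sudakov~\cite{MPS} did so independently for proper colourings. Chakraborti, Christoph, Hunter, Montgomery and Petrov~\cite{CCHMP} needed no local condition, but their transversals may miss $n^{1-\Omega(1)}$ rows. We remove both the local condition and the leftover.

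\begin{corollary}\label{cor:array}
For every $\beta>0$ and all sufficiently large $n$, every $(1-\beta)n$-bounded $n\times n$ array has a decomposition into $n$ full transversals.
\end{corollary}

\subsection{Rainbow Hamilton cycles in complete graphs}
Albert, Frieze and Reed~\cite{AFR} proved that $cn$-bounded colourings of $K_n$ contain rainbow Hamilton cycles, for a small $c>0$. No constant above $1/2$ is possible, as $n$ colours are needed. In~\cite{KKKO}, $(1-o(1))n/2$-bounded colourings were shown to have approximate decompositions into rainbow Hamilton cycles, provided they are locally $o(n/\log^4n)$-bounded. For proper colourings see also~\cite{MPS} and the recent proof of Andersen's conjecture~\cite{BMMP}. For single copies of other spanning graphs in locally $O(1)$-bounded colourings see~\cite{EGJ2}. Without a local condition, almost spanning rainbow paths were found in~\cite{CCHMP}.

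\begin{corollary}\label{cor:Kn}
For every $\beta>0$ and all sufficiently large $n$, every $(1-\beta)\frac n2$-bounded colouring of $K_n$ contains $\lfloor (n-1)/2\rfloor$ edge-disjoint rainbow Hamilton cycles.
\end{corollary}

\subsection{Quasirandom graphs and expanders}
Following~\cite{KKKO}, call an $n$-vertex graph \emph{$(\eta,d)$-quasirandom} if all degrees are $(d\pm\eta)n$ and all but $\eta n^2$ pairs have $(d^2\pm\eta)n$ common neighbours. The first assertion below is \cite[Theorem~1.7]{KKKO} with its local hypothesis deleted.

\begin{theorem}\label{thm:quasi}
For all $\beta,d_0>0$ there are $\eta>0$ and $n_0$ with the following property. Let $G$ be an $(\eta,d)$-quasirandom graph on $n\ge n_0$ vertices, where $d\ge d_0$, with a $\frac12(1-\beta)dn$-bounded colouring. Then some edge-disjoint rainbow Hamilton cycles cover all but a $\beta$-proportion of the edges of $G$. If $G$ is regular of even degree, they can be chosen to cover all edges.
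\end{theorem}

All of these results come from one theorem on digraphs. A digraph is \emph{$r$-regular} if all its in- and outdegrees equal $r$. For such a digraph let $\lambda(G):=\|A_G-\frac rnJ\|$ be the second singular value of its adjacency matrix, where $J$ is the all-ones matrix.

\begin{theorem}\label{thm:main}
For every $\beta>0$ there is $n_0$ with the following property. Let $G$ be an $r$-regular digraph on $n\ge n_0$ vertices with $r\ge\beta n$ and $\lambda(G)\le(1-\beta)r$. Then every $(1-\beta)r$-bounded colouring of $G$ has a decomposition into rainbow directed Hamilton cycles.
\end{theorem}

The uncoloured case follows from the theorem of K\"uhn and Osthus~\cite{KO} on robust outexpanders, which we do not use.

The proof builds on several earlier ideas. Reserving colours for the centres of large monochromatic stars by a random matching, before a nibble, is the approach of~\cite{CCHMP}; see also the dependent rounding of~\cite{CVZ}. These random matchings may miss vertices, which we cannot allow. We therefore use a Markov chain driven by random augmenting walks, like those in~\cite{GKK}, and analyse it in the spirit of~\cite{Cha}. We connect vertices by conditioned random walks (cf.~\cite{BJ}), use an absorbing path~\cite{RRS}, and remove spanning subgraphs one at a time while tracking codegrees (cf.~\cite{ABHP}). Our final absorber follows the philosophy of refined absorption~\cite{DP} and contains robustly matchable bipartite graphs, as introduced in~\cite{Mon}.

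Section~\ref{sec:prel} contains tools. Section~\ref{sec:frac} constructs a random fractional matching adapted to the colouring, and Section~\ref{sec:approx} turns it into Hamilton cycles. The exact decomposition is obtained in Section~\ref{sec:exact}.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}
Constants in hierarchies are chosen from right to left, and we ignore rounding where it is harmless. Until Section~\ref{sec:deduce} we fix
\[1/n\ll\rho\ll\delta\ll\theta\ll\alpha\ll1/L\ll\eps\le 1/10,\qquad L\equiv1\pmod4,\]
and put $K:=20L$, $R:=4K/\eps$, $\tau:=n^{-\theta}$ and $\xi:=\tau^{1/40}$. Implicit constants may depend on these constants, and $\tO,\tOm$ also hide powers of $\log n$. An event holds \emph{w.v.h.p.}\ if it fails with probability $n^{-\omega(1)}$. We suppress additive errors of this size.

Digraphs have no loops or repeated edges, and have a common vertex set $V$ of size $n$. We regard a digraph as a bipartite graph between two copies $V^+,V^-$ of $V$, whose elements we call \emph{slots}. The edge from $u$ to $v$ is $u^+v^-$. Paths are paths in this bipartite graph, unless they are called directed. Edge weights are viewed as $V^+\times V^-$ matrices, and row and column sums are called \emph{line sums}. The colouring is $\phi$, it uses a fixed set of at most $5n$ colours, and $d_c(v)$ is the number of edges of colour $c$ at the slot $v$.

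A coloured digraph $G$ is \emph{$\beta$-good} if
\begin{itemize}
\item it is $r$-regular for some $r\ge n^{1-\rho}$, and $\lambda(G)\le(1-\beta)r$;
\item any two slots have at most $r^2/(\beta n)$ common neighbours;
\item its colouring is $(1-\beta)r$-bounded.
\end{itemize}
\emph{Good} means $\eps$-good. Suppose that we delete $o(r)$ edges at each slot of a $\beta$-good digraph and add $o(r^2/n)$ edges at each slot and of each colour. If the result is regular of degree at least $n^{1-\rho}$, then it is $(\beta-o(1))$-good. We use this without further comment.

\subsection{Probabilistic tools}
Besides the inequalities of Chernoff and McDiarmid, we use the following two.

\begin{theorem}[\cite{Fre,Tro}]\label{thm:conc}
{\rm(i)} Let $X_0,\dots,X_s$ be a martingale with increments bounded by $\vartheta$, whose conditional variances sum to at most $\sigma^2$. Then $\PP[|X_s-X_0|\ge t]\le2e^{-t^2/(2\sigma^2+\vartheta t)}$.

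{\rm(ii)} Let $Z_i$ be independent $n\times n$ matrices with mean zero and norm at most $\vartheta$. If $\sum\EE Z_iZ_i^T$ and $\sum\EE Z_i^TZ_i$ have norm at most $\sigma^2$, then $\PP[\|\sum Z_i\|\ge t]\le2ne^{-t^2/(2\sigma^2+\vartheta t)}$.
\end{theorem}

Part (i) immediately gives the following.

\begin{proposition}\label{prop:sparse}
Let a random multiset $Y$ be built in steps, each adding $\tO(1)$ elements. Suppose that step $i$ adds $u$ with conditional probability at most $p_i(u)$, where $\sum_ip_i(u)\le\mu$ for all $u$. If a weight function $\omega\ge0$ has total $\tO(1)$ and maximum $\tO(\mu)$, then w.v.h.p.\ $\omega(Y)=\tO(\mu)$.
\end{proposition}

\subsection{Regular subgraphs}
\begin{lemma}\label{lem:reg}
Let $0<\beta\le1$ and $\Delta\le\beta r/2$. Suppose that all slots of $G$ have degree in $[r-\Delta,r]$, and that $e(S,T)\le(1-\beta)r|S|$ whenever $S\subseteq V^+$, $T\subseteq V^-$ and $|S|=|T|\le2n/3$. Then $G$ has a $k$-regular spanning subgraph for every integer $0\le k\le r-2\Delta/\beta$.
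\end{lemma}
\begin{proof}
By max-flow min-cut, we need $e(S,V^-\setminus T)\ge ks$ whenever $s:=|S|-|T|>0$. Taking complements and exchanging the sides if necessary, assume $|S|+|T|\le n$. If $s\ge\beta|S|/2$, then $e(S,V^-\setminus T)\ge rs-\Delta|S|\ge ks$. Otherwise $|S|\le2n/3$, and $e(S,V^-\setminus T)\ge(\beta r-\Delta)|S|\ge rs$.
\end{proof}
By the expander mixing lemma, every subgraph of a good digraph of degree $r$ satisfies the condition on $e(S,T)$ with $\beta=\eps/3$.

\subsection{Matchings in hypergraphs}
\begin{theorem}[Ehard, Glock and Joos {\cite[Theorem~1.2]{EGJ}}]\label{thm:EGJ}
Let $0<\sigma<1$, $k\ge2$ and $\sigma':=\sigma/50k^2$, and let $\Delta$ be sufficiently large. Let $\mathcal H$ be a $k$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\sigma}$ and at most $\exp(\Delta^{\sigma'^2})$ edges. Given at most $\exp(\Delta^{\sigma'^2})$ non-negative edge weightings $\omega$ with $\omega(E(\mathcal H))\ge\Delta^{1+\sigma}\max\omega$, there is a matching $M$ with $\omega(M)=(1\pm\Delta^{-\sigma'})\omega(E(\mathcal H))/\Delta$ for each of them.
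\end{theorem}

\begin{corollary}\label{cor:nibble}
Consider a hypergraph with at most $n^2$ edges, of size at most $3$, and weights $x_e\ge0$. Suppose that each vertex lies in edges of total weight at most $1$, and each pair in edges of total weight at most $\tau^{1/2}$. Given at most $n^3$ weightings $\omega\ge0$ with $\sum\omega(e)x_e\ge\tau^{-1/2}\max\omega$, there is a random matching $M$ which always satisfies $\omega(M)\ge(1-n^{-3\delta})\sum\omega(e)x_e$, and for which $\PP[e\in M]\ge(1-n^{-3\delta})x_e-n^{-10}$ for all $e$.
\end{corollary}
\begin{proof}
Put $\Delta:=n^{20}$. Replace each $e$ by $\lfloor\Delta x_e\rfloor$ copies, padded to size $4$ with new vertices. Apply Theorem~\ref{thm:EGJ}, with $\sigma=\theta/50$, to $\Delta$ disjoint copies of this hypergraph. Use each $\omega$ on each copy and, for each $e$ with $x_e\ge n^{-10}$, the indicator of all edges arising from $e$. Now restrict the matching to a uniformly random copy.
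\end{proof}

\subsection{Random assignments}\label{sec:chain}
Let $I$ be a set of \emph{agents}, with $n\le|I|\le9n$. Each agent $i$ has a probability distribution $y(i,\cdot)$ on the colours and an extra symbol $\star$. Assume that
\begin{equation}\label{eq:slack}
y(c):=\textstyle\sum_iy(i,c)\le1-\eps/2\quad\text{for every colour }c.
\end{equation}
An \emph{assignment} $N$ gives each agent a colour or $\star$, with no colour given twice. A colour which no agent holds is \emph{free}.

Fix $N$. In an \emph{eviction walk}, the current agent $i$ picks an element from $y(i,\cdot)$. If this is $\star$ or a free colour, the walk stops. Otherwise it continues from the holder of that colour. Start such walks from each $i$ at rate $s_i$, where $s_i:=1$ if $N(i)=\star$ and $s_i:=1-y(N(i))\ge\eps/2$ otherwise. The transition matrix $U$ of the walk has column sums at most $1-\eps/2$, and $s=\one-\one U$. Hence $\sum_{k\ge0}sU^k=\one$, that is, every agent is visited at total rate exactly $1$. Also $\|sU^k\|_\infty\le(1-\eps/2)^k$.

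Erasing loops splits a walk into a path and some cycles. Each of these is a \emph{move}: giving its agents the elements they picked produces a new assignment. The path frees the colour, if any, of its first agent. Discard all moves with more than $\log^2n$ agents; these have total rate $n^{-\omega(1)}$. Then
\begin{equation}\label{eq:rate}
\text{the moves in which $i$ picks $c$ have total rate $y(i,c)$.}
\end{equation}
Consider the Markov chain which performs each move with probability equal to its rate divided by $|I|$. Write $\cL g(N)$ for $|I|$ times the expected change of a function $g$ in one step from $N$. From now on $N$ has a stationary distribution of this chain, so $\EE\cL g(N)=0$ for all $g$.

\begin{lemma}\label{lem:drift}
Let $|g|,|a|\le n^{O(1)}$ and $1\le b=O(1)$. Suppose that a move changes $g$ by at most $\sum_u\vartheta_u$, summed over the agents $u$ it involves and the colours $u$ whose holder it changes. If w.v.h.p.\ $\cL g(N)\ge a-bg(N)$, then w.v.h.p.\ $g(N)\ge a/b-\tO(\|\vartheta\|_2)$.
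\end{lemma}
\begin{proof}
Run the stationary chain for $t:=|I|\log^2n$ steps. W.v.h.p., at every step
\[g(N_j)-a/b\ge(1-b/|I|)\,(g(N_{j-1})-a/b)+Y_j,\]
where the $Y_j$ are the martingale differences of $g(N_j)$. A move affects $\tO(1)$ agents and colours, and each is affected at rate at most $2$. By Cauchy--Schwarz, $Y_j$ has size $\tO(\|\vartheta\|_2)$ and conditional variance $\tO(\|\vartheta\|_2^2/|I|)$. Apply Theorem~\ref{thm:conc}(i) to $\sum_j(1-b/|I|)^{t-j}Y_j$.
\end{proof}

\begin{lemma}\label{lem:assign}
For each agent $i$ let $f_i$ be a polynomially bounded function of $N(i)$.
\begin{itemize}
\item[(i)] $N(i)$ has distribution $y(i,\cdot)$.
\item[(ii)] If $|f_i|\le\vartheta_i$ for all $i$, then w.v.h.p.\ $\sum f_i=\sum\EE f_i\pm\tO(\|\vartheta\|_2)$.
\item[(iii)] There are $\gamma_{ij}\ge0$, not depending on the $f_i$, with $\sum_j\gamma_{ij}=\tO(1)$ and the following property. For any at most four distinct agents with $|f_i|=\tO(1)$, we have $\EE\prod f_i=\prod\EE f_i\pm\tO(\sum_{i\ne j}\gamma_{ij})$.
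\end{itemize}
\end{lemma}
\begin{proof}
By~\eqref{eq:rate}, $\cL f_i=\sum_cy(i,c)f_i(c)-f_i$. This gives (i), and (ii) follows from Lemma~\ref{lem:drift}. Let $\gamma_{ij}$ be the expected rate of moves involving both $i$ and $j$. In (iii) we may assume that the functions, say $k$ of them, have mean zero. Then $\cL\prod f_i=-k\prod f_i$, up to an error from moves which involve at least two of the agents. Take expectations.
\end{proof}

\section{Fractional matchings adapted to the colouring}\label{sec:frac}
Throughout this section $G$ is good and has degree $r$. The plan is as follows.
\begin{itemize}
\item A random assignment reserves colours for the centres of large monochromatic stars. It leaves other colours to be shared by the remaining edges.
\item Some pairs of colours can never both be available at a given slot. We show that this is essentially the only local obstruction, and that $G$ has many paths which avoid it.
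\item We obtain two fractional matchings on the available edges. One is nearly uniform in expectation and will be rounded by the nibble. The other has a spectral gap and will be used to complete the cycle.
\end{itemize}

\subsection{Stars and clashes}
A colour $c$ is \emph{heavy} at a slot $v$ if $d_c(v)\ge\tau r$. An edge is \emph{light} if its colour is heavy at neither end. For every other edge, choose as its \emph{centre} an end at which its colour is heavy. For $c$ heavy at $v$, the \emph{star} $S_{vc}$ consists of the edges of colour $c$ centred at $v$. A colour is heavy at no more than $2/\tau$ slots, so $|S_{vc}|\ge d_c(v)-2/\tau$. The edges at $v$ which are not centred at $v$ are \emph{loose} at $v$, and at most $\tau r$ of them have any one colour. Let $q_vr$ be their number, and call $v$ \emph{anchored} if $q_v<1/\log n$. Let $l_c$ be the number of light edges of colour $c$.

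We use two agents $v,\hat v$ for each slot $v$, and one agent $\hat c$ for each colour $c$. Put
\[y(v,c):=\begin{cases}|S_{vc}|/((1-q_v)r)&v\text{ anchored},\\|S_{vc}|/r&\text{otherwise},\end{cases}\qquad y(\hat v,c):=\frac{\eps|S_{vc}|}{8r},\qquad y(\hat c,c):=\frac{l_c}r+\frac\eps8,\]
and give all remaining probability to $\star$. Then~\eqref{eq:slack} holds. Let $N$ be the random assignment of Section~\ref{sec:chain}. Note that w.v.h.p.\ every anchored slot holds a colour.

A colour $c$ is \emph{fat} at $v$ if $d_c(v)\ge r/\log n$, and \emph{big} at $v$ if $d_c(v)\ge\alpha r$. A slot is \emph{tight} if at least $(1-\eps/4)r$ of its edges have colours which are big at it. Let $B$ be the bipartite graph joining each tight slot to its big colours, and write $B(S)$ for the neighbourhood of $S$. Note that $B$ has maximum degree at most $2/\alpha$.

Two colours are \emph{near} if their distance in $B$ is at most $R$. Two slots are \emph{near} if they belong to the same vertex, or if a colour fat at one is near a colour fat at the other. So each colour is near $O(1)$ colours, including itself, and each slot is near $\tO(1)$ slots. Colours $c,c'$ \emph{clash at $v$} if $c=c'$, or if $c,c'\in B(S)$ for some set $S\not\ni v$ of tight slots with $|B(S)|=|S|+1$.

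\begin{lemma}\label{lem:clash}
Every set $S$ of tight slots has $|B(S)|\ge(1+\eps/2)|S|$. Clashing at $v$ is an equivalence relation, and the colours in one class cover at most $(1-\eps)r$ edges at $v$.
\end{lemma}
\begin{proof}
Count edges with big colours at the slots of $S$. Only $O(1)$ edges of each colour are counted twice, so $(1-\eps/4)r|S|\le((1-\eps)r+O(1))|B(S)|$. This proves the first claim. Now suppose that $|B(S)|=|S|+1$, $|B(S')|=|S'|+1$ and $B(S)\cap B(S')\neq\emptyset$. Then $|B(S)\cap B(S')|\ge|S\cap S'|+1$, so $|B(S\cup S')|=|S\cup S'|+1$. Hence each class is a single colour or a set $B(S)$ as in the definition. In the second case, the number of its edges at $v$ is at most $(1-\eps)r(|S|+1)-(1-\eps/4)r|S|+O(1)\le(1-\eps)r$.
\end{proof}

\subsection{Prescribing part of the assignment}
A \emph{programme} $\pi$ is a sequence of at most $K$ \emph{instructions} $i\to c$, each with $y(i,c)\ge\tau^2$. Its agents are distinct and its colours are distinct, though $\star$ may be repeated. We also require:
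\begin{itemize}
\item[(F1)] no three of its colours are pairwise near;
\item[(F2)] if two of its colours are near, then there is a slot $v$ at which they do not clash, such that the agent $v$ has an instruction preceding the instruction for the later of the two colours.
\end{itemize}
We say that $\pi$ \emph{holds} if $N(i)=c$ for all its instructions, and put $y(\pi):=\prod y(i,c)$.

\begin{lemma}\label{lem:prog}
{\rm(i)} Each programme $\pi$ holds with probability $\Omega(y(\pi))$.

{\rm(ii)} Let $\nu$ be a distribution on programmes which mentions each agent and each colour with probability at most $n^{-1/3}$. Then w.v.h.p.\ $\sum_\pi\nu(\pi)\one[\pi\text{ holds}]/y(\pi)=\Omega(1)$.

Both parts remain true if nearness and clashes are defined in a good digraph $G^*\supseteq G$ of degree $(1+o(1))r$.
\end{lemma}
\begin{proof}
We use only the following facts about $y$, which also hold when $B$ comes from $G^*$. Each edge $vc$ of $B$ has $y(v,c)\ge\alpha/2$. Each agent other than a tight slot gives total probability at least $\eps/5$ to $\star$ and to colours of probability at most $2\alpha$.

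Suppose that an assignment obeys an initial segment of $\pi$, whose colours form the set $Y$. Suppose also that the next instruction involves a colour $c$, which is held by $i_0$. We claim that the eviction walk from $i_0$ avoids picking from $Y$ with probability $\Omega(1)$.

Let $h(i)$ be the probability that the walk from $i$ picks a colour in $Y$. Then $\sum s_ih(i)\le|Y|$ by~\eqref{eq:rate}. So at most $4K/\eps$ agents are \emph{trapped}, meaning that $h(i)>1/2$. Call an agent an \emph{exit} unless it is a trapped tight slot. The walk from an exit avoids $Y$ with probability at least $\eps/20$, because only $K+4K/\eps\ll\eps/\alpha$ colours are held by trapped agents or lie in $Y$. So assume that $i_0$ is not an exit.

Let $S$ be the set of non-exits reachable from $i_0$ through non-exits, by picking big colours outside $Y$. Then $|S|=O(1)$. If some colour in $B(S)\setminus Y$ is free or held by an exit, the claim follows. Otherwise all these colours are held by members of $S$, so $|B(S)\setminus(Y\cup\{c\})|<|S|$. Members of $S$ hold colours outside $Y$, so none of them has been instructed yet. Take a minimal $S'\subseteq S$ satisfying the same inequality. By Lemma~\ref{lem:clash}, $|S'|<2K/\eps$, and by minimality $S'\cup B(S')$ is connected in $B$. Hence the colours of $B(S')$ are pairwise near. By (F1) and Lemma~\ref{lem:clash}, exactly two of them lie in $Y\cup\{c\}$, and $|B(S')|=|S'|+1$. So these two clash at every slot which has been instructed. This contradicts (F2) and proves the claim.

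Now carry out each instruction $i\to c$ in two stages: first make $c$ free (if $c\neq\star$), and then give it to $i$. Let $E_j$ be the event that the assignment is in the state required after $j$ stages. Let $w_j$ be the product of $1/y(i,c)$ over the instructions completed by then. If $E_j$ holds and $E_{j+1}$ does not, then $E_{j+1}$ is entered at rate $\Omega(w_j/w_{j+1})$. For a first stage this is the claim. For a second stage, use the walk in which $i$ picks $c$ at once. Each $E_j$ is left at rate at most $K+1$. Therefore, for some constants $a>0$ and $b\ge1$,
\[\cL(w_{j+1}\one_{E_{j+1}})\ge aw_j\one_{E_j}-bw_{j+1}\one_{E_{j+1}}.\]
This remains true for an empty stage, so we may pad all programmes to $2K$ stages. Taking expectations gives (i) by induction. For (ii), average over $\nu$ and apply Lemma~\ref{lem:drift} inductively. We may take $\vartheta_u$ to be $\tau^{-2K}$ times the probability that $u$ is mentioned, so that $\|\vartheta\|_2\le n^{-1/7}$.
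\end{proof}

\subsection{Safe paths}
Two distinct edges at a slot $v$ form a \emph{corner}. It is \emph{pure} if both lie in the same star centred at $v$. It is \emph{safe} if one of the following holds:
\begin{itemize}
\item it is pure;
\item its two colours are not near;
\item its two colours do not clash at $v$, and one of its edges lies in a star $S_{vc}$ with $c$ fat at $v$.
\end{itemize}
A path is \emph{safe} if its corners are safe, no two of its slots are near, and disjoint edges have colours which are not near. Here we exempt the pair of end slots and the pair of end edges.

\begin{lemma}\label{lem:paths}
Let $A,A'$ be sets of at least $\sqrt n$ edges at $a\in V^+$ and $b\in V^-$, respectively. There is a distribution $\nu$ on safe $a$--$b$ paths of length $L$, with end edges in $A$ and $A'$, such that:
\begin{itemize}
\item[(i)] a given pair is the pair of end edges with probability $O(1/(|A||A'|))$, and a given edge is an inner edge with probability $O(1/(r\min\{|A|,|A'|\}))$;
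\item[(ii)] $\nu(P)=\tO\big(\frac{n}{|A||A'|r^{L-2}}\prod\frac r{|S_{vc}|}\big)$, where the product is over the stars forming pure corners of $P$ between inner edges.
\end{itemize}
\end{lemma}
\begin{proof}
Divide the edges at each slot $v$ into \emph{types}: each star at $v$ is a type, and the loose edges form one more. Two types are \emph{parallel} if they are equal, or are stars whose colours clash at $v$. Define symmetric transition matrices $T^\pm$ on $E(G)$ as follows. From an edge $e$ with end $v\in V^\pm$, move with probability $1/(2r)$ to each edge at $v$ whose type is not parallel to that of $e$. Otherwise move to a uniformly random edge of the type of $e$.

Let $\Pi^\pm$ average a function over the edges at each slot of $V^\pm$. At a slot, $T^\pm$ kills the functions with mean zero on every type. On functions constant on types, it is the identity minus half the weighted Laplacian of a complete multipartite graph. The non-zero eigenvalues of this Laplacian are $1$ and numbers $1-p$, where $p$ is the proportion of edges in a part with at least two types. By Lemma~\ref{lem:clash}, $p\le1-\eps$. Thus
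\[\|T^\pm f\|^2\le\|f\|^2-\tfrac\eps2\|f-\Pi^\pm f\|^2.\]
Let $f$ have mean zero and norm $1$, and put $g:=T^-f$. Since $\|\Pi^+\Pi^-f\|\le\lambda(G)/r\le1-\eps$, we have $\|g\|\le1-\eps+\|f-\Pi^-f\|+\|g-\Pi^+g\|$. Distinguishing whether the last two terms sum to at most $\eps/2$, we obtain $\|T^+T^-f\|\le1-\eps^3/32$. The same holds for $T^-T^+$.

Choose $e_1\in A$ uniformly. Continue with $e_2,e_3,e_4$, each uniform among the edges which form a safe corner with the previous one at its far end. There are always at least $\eps r/2$ choices. Indeed, at least $\eps r$ edges have a non-clashing colour, and only $O(r/\log n)$ of these give an unsafe corner. By the codegree condition, whatever $e_1$ is, the density $f$ of $e_4$ with respect to the uniform distribution on $E(G)$ is at most $8/\eps^4$. Choose $e_L,\dots,e_{L-3}$ similarly from $A'$, and let $f'$ be the density of $e_{L-3}$.

Give the walk $e_1\dots e_L$ a weight equal to $nr$ times the probability of these choices, times the product of the appropriate entries $T^\pm(e_j,e_{j+1})$ for $4\le j\le L-4$. The total weight is the normalised inner product of $f$ with the image of $f'$ under an alternating product of $T^+$ and $T^-$. As $1/L\ll\eps$, it is at least $1/2$. The bounds on $f$ and $f'$ show that the weights satisfy (i).

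Delete the walks in which some $T^\pm$-step repeats an edge, forms an unsafe corner, or stays within the loose type of an anchored slot. From a uniformly random edge, each of these has probability $O(1/\log n)$. For unsafe corners, this is because they involve near colours, and either both colours are not fat or one edge is loose. As $f$ and $f'$ are bounded, we lose weight $o(1)$. The remaining weights satisfy (ii).

In particular, they are at most $n^{2\theta L}$ times the probabilities obtained by choosing all inner slots independently and uniformly, the first and last from those allowed by $A$ and $A'$. Under that distribution, the remaining conditions for safety fail with probability $\tO(n^{-1/2})$. So deleting the unsafe walks also loses weight $o(1)$. Normalise.
\end{proof}

\subsection{Two fractional matchings}
Put
\[\kappa_{vc}:=\frac{\one[N(v)=c]}{y(v,c)},\qquad\hat\kappa_{vc}:=\frac{\one[N(\hat v)=c]}{y(\hat v,c)},\qquad\zeta_c:=\frac{\one[N(\hat c)=c]}{y(\hat c,c)}.\]
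Let $\chi_v:=1$ if $v$ is anchored, and $\chi_v:=\one[N(v)=\star]/q_v$ otherwise. All these variables have mean $1$, and $\chi_v,\zeta_c\le\log n$. For an edge $e=vw$ of colour $c$ define
\[(x^*_e,z_e):=\begin{cases}\big(\kappa_{vc}\chi_w/r,\ (\kappa_{vc}+\hat\kappa_{vc})/r\big)&\text{if }e\in S_{vc},\\\big(\zeta_c\chi_v\chi_w/r,\ \zeta_c/r\big)&\text{if $e$ is light}.\end{cases}\]
The entries of $z$ are $O(1/(\tau r))$. The light edges of one colour have total $z$-weight at most $1$, and $z$-weight $O(\tau)$ at any slot. By Lemma~\ref{lem:assign}(ii), w.v.h.p.\ all line sums of $z$ are $O(1)$.

Correlations may spoil a few line sums of $x^*$, so we correct it. A \emph{test set} is a colour class or a set of edges at one slot.

\begin{lemma}\label{lem:x}
There are weights $x$ determined by $N$, with $x^*/\log^2n\le x\le z\log^2n$, and an event $\cE$ of probability at least $1-\xi$, such that:
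\begin{itemize}
\item[(i)] on $\cE$, all line sums of $x$ are $1\pm\xi$, and the light edges of each colour have total weight at most $(1+\eps/8)^{-1}+\xi$;
\item[(ii)] $\EE[\one_\cE x(E)]\ge|E|/r-\xi$ for every test set $E$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $m:=\tau^{-1/16}$. Call a light edge \emph{tiny} at its end $u$ if at most $m$ light edges at $u$ have its colour. For a set $E$ of edges at $u$, let $\Delta_u(E):=\frac1r\sum(\zeta_{\phi(uw)}\chi_w-1)$, summed over the $uw\in E$ which are tiny at $u$. Write $\Delta_u$ when $E$ consists of all edges at $u$. For a colour $c$, let $\Delta_c:=\frac1r\sum(\chi_v\chi_w-1)$, summed over its edges $vw$ which are tiny at both ends.

Call $u$ \emph{exceptional} if the sum of $\gamma_{w\hat c}$ over the light edges $uw$, with $c=\phi(uw)$, exceeds $\tau^{1/2}r$. Call $c$ exceptional if the sum of $\gamma_{vw}$ over its edges exceeds $\tau^{1/2}r$. Since $\sum_j\gamma_{ij}=\tO(1)$, and each slot has at most $\tau r$ light edges of one colour, there are $\tO(\tau^{1/2}n)$ exceptional slots and colours. For the others,
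\begin{equation}\label{eq:var}
\EE\Delta_u(E)^2,\ \EE\Delta_c^2=\tO(\tau^{1/2}).
\end{equation}
To see this, expand the square. Only $O(mr)$ pairs of terms share an agent, and we apply Lemma~\ref{lem:assign}(iii) to the rest. The $\gamma_{ij}$ linking two different terms sum to $\tO(mr)$, and those within one term sum to $O(\tau^{1/2}r^2)$.

Call a slot or colour \emph{bad} if it is exceptional or its $\Delta$ exceeds $\tau^{1/8}$ in absolute value. By~\eqref{eq:var} and Markov's inequality, with probability $1-\tO(\tau^{1/8})$ at most $\tau^{1/8}n$ are bad. Obtain $x$ from $x^*$ by omitting factors on light edges $vw$ as follows. Omit $\chi_w$ if the edge is tiny at $v$ and $v$ is bad. Omit both $\chi_v$ and $\chi_w$ if the edge is tiny at both ends and its colour is bad.

Suppose that at most $\tau^{1/8}n$ slots and colours are bad, and let $E$ be a set of edges at $u$. Omissions caused by anything other than $u$ affect $O(m\tau^{1/8}n)$ of these edges, which contributes $\tO(\tau^{1/16}n^\rho)$. By Lemma~\ref{lem:assign}(ii), w.v.h.p.\ we may replace the following factors by $1$, in order:
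\begin{itemize}
\item the $\chi_w$ within each star centred at $u$, and the $\kappa_{wc}$ on edges centred at their other end;
\item the $\chi_w$ within each colour having $d>m$ light edges at $u$, at a cost of $\tO(\sqrt d/r)$ for that colour;
\item the $\zeta_c$ on these edges, and also on the tiny edges if $u$ is bad.
\end{itemize}
The total error is $\tO(\tau^{1/32})$. So, with $E'$ the set of edges of $E$ which are loose at $u$,
\[x(E)=\frac1r\Big(\sum_{e\in E\setminus E'}\kappa_{u\phi(e)}+\chi_u|E'|\Big)+\one[u\text{ is not bad}]\,\chi_u\Delta_u(E)\pm\tO(\tau^{1/32}).\]
The first term is $\tO(1)$ and has mean $|E|/r$. It equals $1$ when $E$ consists of all edges at $u$.

The argument for a colour $c$ is the same. Group each light edge which is not tiny at both ends under an end $v$ where it is not tiny. Replace first the factors at the other ends, and then the $\chi_v$. We find that the light edges have total weight $\zeta_cl_c/r\pm\tO(\tau^{1/32})$, and the other edges have total weight $\sum_v\kappa_{vc}|S_{vc}|/r\pm\tO(\tau^{1/32})$. Note that $\zeta_cl_c/r\le(1+\eps/8)^{-1}$.

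Let $\cE$ be the event that at most $\tau^{1/8}n$ slots and colours are bad, and that these estimates hold for all whole lines and colours. Then (i) holds, and (ii) follows using~\eqref{eq:var}.
\end{proof}

\begin{lemma}\label{lem:W}
W.v.h.p., if $\cE$ holds then there is a matrix $0\le W_0=\tO(z)$ with line sums $1\pm\xi$ such that $f^TW_0g\le1-\tOm(1)$ for all unit vectors $f,g\perp\one$.
\end{lemma}
\begin{proof}
For a walk $P$ of length $L$ from $V^+$ to $V^-$, let $\mathrm{wt}(P)$ be the product of $z$ over its odd-numbered edges and $x$ over its even-numbered edges. Let $Z_{ab}$ be the total weight of the $a$--$b$ walks. We first show that w.v.h.p.
\begin{equation}\label{eq:Z}
Z_{ab}=\tOm(1/n)\quad\text{for all }a\in V^+,\ b\in V^-.
\end{equation}
A \emph{monochromatic bundle} at a slot is a star centred there, or the set of its light edges of one colour if there are at least $\sqrt n$ of them. The remaining edges at the slot form a \emph{mixed bundle} if there are at least $r/(2\log n)$ of them. A mixed bundle has at most $2\sqrt n$ edges of each colour. Let $\sigma(A)$ be the common value of $z$ on $A$ if $A$ is monochromatic, and $1/r$ if it is mixed. W.v.h.p., at every slot $a$,
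\begin{equation}\label{eq:bundle}
\textstyle\sum_A\sigma(A)|A|=\tOm(1).
\end{equation}
Indeed, if $a$ holds a colour, use that star. Otherwise $q_a\ge1/\log n$. Then either there is a mixed bundle, or we apply Lemma~\ref{lem:assign}(ii) to the light bundles.

Fix bundles $A$ at $a$ and $A'$ at $b$, and take $\nu$ from Lemma~\ref{lem:paths}. If both are mixed, condition on the colours of the end edges not being near, which has probability $1-o(1)$. For each path $P$ we define a programme $\pi_P$, ignoring end edges in monochromatic bundles. For each even edge, include the instructions needed to make its $x^*$-weight positive. For each odd edge of colour $c$, include $\hat c\to c$ if it is light. If it lies in $S_{vc}$, include nothing if the corner at $v$ is pure. Otherwise include $v\to c$ if $v$ has no instruction yet, and $\hat v\to c$ if it has one.

Since $P$ is safe, the agents and colours are distinct and (F1) holds. Two near colours of $\pi_P$ meet at a corner, at $v$ say, where they do not clash, and one of its two edges is centred at $v$. So $v$ is instructed to take $\star$ or one of the two colours. Put all instructions $v\to\star$ first. In the other case, put the instruction of $v$ before that of the other colour. These constraints relate only consecutive edges of a path, so they can all be met. This gives (F2).

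If $\pi_P$ holds, then by Lemma~\ref{lem:paths}(ii) and $x\ge x^*/\log^2n$,
\[\mathrm{wt}(P)=\tOm\Big(\frac{\sigma(A)\sigma(A')}{r^{L-2}y(\pi_P)}\prod\frac r{|S_{vc}|}\Big)=\tOm\Big(\frac{\sigma(A)|A|\,\sigma(A')|A'|}n\cdot\frac{\nu(P)}{y(\pi_P)}\Big).\]
Here a pure corner contributes the factor $1/y(v,c)$ twice to the weight, but only once to $1/y(\pi_P)$. By Lemma~\ref{lem:paths}(i), we may apply Lemma~\ref{lem:prog}(ii). Summing over $A$ and $A'$ and using~\eqref{eq:bundle} proves~\eqref{eq:Z}.

Send a flow of $\mathrm{wt}(P)/(nZ_{ab})$ along each $a$--$b$ walk $P$, for all $a,b$. Let $F^+(e)$ and $F^-(e)$ be the total flow using $e$ in odd and in even positions. As $x$ and $z$ have bounded line sums, \eqref{eq:Z} gives $F^+=\tO(z)$ and $F^-=\tO(x)$. All line sums of $F^+-F^-$ equal $1$. Choose $\mu=\tOm(1)$ with $\mu\le1/2$ and $\mu F^-\le x/4$, and put $W_0:=(1-\mu)x+\mu(F^+-F^-)$. Then $W_0\ge\mu(F^++F^-)$. Applying Cauchy--Schwarz along each walk gives
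\[2=\frac1n\sum_{a,b}(f_a-g_b)^2\le\frac L\mu\sum_{u,w}W_0(u,w)(f_u-g_w)^2\le\frac L\mu\big(2+2\xi-2f^TW_0g\big).\qedhere\]
\end{proof}

\section{Approximate decompositions}\label{sec:approx}

\subsection{One rainbow Hamilton cycle}
A path of odd length is \emph{on} if we select its odd-numbered edges, and \emph{off} if we select its even-numbered edges. A \emph{switch} is a graph with at most $K$ edges which consists of one, two or three internally disjoint paths between a slot in $V^+$ and a slot in $V^-$, each of length $1$ modulo $4$. A \emph{state} turns one of these paths on and the others off, and so is a perfect matching of the switch. A switch is \emph{safe} if it is a single edge or satisfies the following.
\begin{itemize}
\item[(S1)] No two of its slots are near.
\item[(S2)] Disjoint edges have colours which are not near.
\item[(S3)] At each slot $v$, either all its edges have the same colour, or no two have near colours, or there are exactly two edges, whose colours do not clash at $v$ and include one which is fat at $v$.
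\end{itemize}
A \emph{flexible cycle} consists of an edge set $F$ and some vertex-disjoint switches, such that $F$ together with any choice of states is a rainbow directed Hamilton cycle.

\begin{lemma}\label{lem:cycle}
Let $G$ be good, of degree $r$.
\begin{itemize}
\item[(i)] There is a random rainbow directed Hamilton cycle $H$ in $G$ with $\PP[H\cap E\ne\emptyset]\ge|E|/r-n^{-\delta}$ for every test set $E$.
\item[(ii)] Let $G^*\supseteq G$ be good, of degree $r+o(r/\log n)$. Let $\cQ$ be a family of safe switches of $G^*$, with each vertex and each colour in at most $m$ of them. Then some flexible cycle with $F\subseteq E(G)$ contains $\tOm(|\cQ|/m)$ members of $\cQ$.
\end{itemize}
\end{lemma}
\begin{proof}
We round $x$ to a linear forest, insert the switches and an absorbing path, close the result into a few long cycles, and absorb these. In (i) put $\cQ:=\emptyset$ and $\eta:=n^{-2\delta}$. In (ii) put $\eta:=\log^{-C}n$, where $C$ is large; the implicit exponents in Steps 1--6 do not depend on $C$. We assume that $\cE$ and all events stated to hold w.v.h.p.\ occur.

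\step{Step 1: labels.} Independently give each colour $c$ with $N(\hat c)=c$ a \emph{label}. This is $0$ with probability $(1+\eps/8)^{-1}$, and otherwise uniform in $\{1,2,3,4\}$. A light edge inherits the label of its colour. An edge is \emph{private} if it lies in a star $S_{vc}$ with $c$ held by $v$ or $\hat v$. Every edge with $z_e>0$ is private or labelled. Private edges of the same colour share a slot, so they never occur together in a directed cycle.

In $W_0$, delete the light edges whose label is not $1$, and divide the weights of the other light edges by the probability of that label. The light edges of one colour form a matrix with line sums $\tO(\tau)$. So by Theorem~\ref{thm:conc}, w.v.h.p.\ this changes $W_0$ by $\tO(\sqrt\tau)$, both in norm and in each line sum. Multiply by $1-2\xi$, and add a non-negative rank one matrix to make all line sums $1$. The resulting doubly stochastic matrix $W$ has entries at most $n^{-0.99}$ and satisfies $\|W-J/n\|\le1-\tOm(1)$. In each line, all but $O(\xi)$ of the weight is on private or label $1$ edges.

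For a slot $v$, define weights on slots and colours as follows. Let $\omega_v(w)$ be the entry of $W$ at the pair $v,w$, and let $\omega_v(c)$ be the weight of the label $1$ edges of colour $c$ at $v$. For a colour $c$, put $\omega_c(v):=\omega_v(c)$. All these functions have total $\tO(1)$ and maximum $\tO(\tau)$. Call a set of slots and colours \emph{sparse} if each of these functions gives it weight $\tO(\eta)$.

\step{Step 2: a linear forest.} In $x$, delete the light edges whose label is not $0$, and multiply the weights of the other light edges by $1+\eps/8$. Put the vertices independently and uniformly into layers $1,\dots,k$, where $k:=\tau^{-1/4}$. Keep only the edges going from a layer to the next one, and multiply their weights by $(1-3\xi)k$. Call the result $\hat x$.

Apply McDiarmid's inequality to the labels and then to the layers, conditioning on the layer of a slot when estimating its own weight. All deviations are w.v.h.p.\ $\tO(\tau^{1/4})$. So the $\hat x$-weight at each slot, and on the light edges of each colour, is at most $1$. Moreover, for each function $\omega$ of Step~1,
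\[\textstyle\sum_{uw}(\omega(u)+\omega(w))\hat x_{uw}\ge\omega(V^+\cup V^-)-\tO(\xi).\]
Represent each private edge by its two slots, and each light edge by its two slots and its colour. Apply Corollary~\ref{cor:nibble}, with the weightings $\omega(u)+\omega(w)$ for those $\omega$ with $\omega(V^+\cup V^-)\ge\eta$. We obtain a rainbow union $M$ of disjoint directed paths, whose set of uncovered slots is sparse. By Lemma~\ref{lem:x}(ii),
\begin{equation}\label{eq:M}
\PP[M\cap E\ne\emptyset]\ge|E|/r-O(n^{-3\delta})\quad\text{for every test set }E.
\end{equation}
Extend $M$ to a perfect matching $M^*$ between $V^+$ and $V^-$ by pairing the uncovered slots arbitrarily.

\step{Step 3: routes.} A \emph{$W$-step} moves from a slot to the other side with probabilities given by $W$. A \emph{route} is a random walk with $t$ such steps. Between consecutive $W$-steps it does nothing (type I), moves to the other slot of the same vertex (type II), or moves along $M^*$ (type III). All these steps are doubly stochastic. Hence, for some $t_0=\tO(1)$, the transition probabilities across $t_0$ consecutive $W$-steps are $(1\pm o(1))/n$. Fix $t=\tO(1)$ with $t\ge10t_0$ and $t\equiv1\pmod4$.

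Given a set $Y$ of slots and colours, call a route \emph{valid} if the following hold.
\begin{itemize}
\item Its $W$-steps are along private or label $1$ edges.
\item Its inner slots and label $1$ colours are distinct and lie outside $Y$.
\item In type I, its inner slots belong to distinct vertices.
\item In type III, any two of its slots belong to vertices at distance at least $n^{0.9}$ in the current union of directed paths and cycles, unless they are its two ends or form a pair of $M^*$.
\end{itemize}

\begin{claim}\label{claim:route}
Let $Y$ be sparse. Suppose that its slots form a union of whole vertices (types I and II) or of pairs of $M^*$ (type III). Let a list of disjoint pairs of slots of $Y$, on opposite sides, be given. Join them in turn by routes conditioned on their ends and on being valid. After each route, add its slots and label $1$ colours to $Y$, taking whole vertices in type I. Then w.v.h.p.\ this succeeds and $Y$ stays sparse. Each slot is added with probability $\tO(\eta)$, and w.v.h.p.\ the $M^*$-partners of the added slots form a sparse set.
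\end{claim}
To prove this, stop the process if $Y$ ceases to be sparse. Consider an event about at most two steps of a route with prescribed ends. Away from these steps there is a gap of $t_0$ consecutive $W$-steps. So the probability of the event is at most twice what it would be if the parts on either side of the gap were independent unconditioned walks from the two ends. For such walks, a step meets $Y$ or uses a forbidden pair with probability $\tO(\eta)$. It repeats a given label $1$ colour with probability $\tO(\tau)$, and it hits a given set of $O(n^{0.9})$ slots with probability $O(n^{-0.09})$. Hence each route is valid with probability at least $1/2$.

Next sum, over all the prescribed ends, the probability that an unconditioned walk is at a given slot $u$ after $j\ge1$ steps. For $j=1$ this is at most $\omega_u(Y)=\tO(\eta)$, and doubly stochastic steps preserve this bound. The corresponding sum for using a label $1$ colour $c$ is at most $\omega_c(Y)$ at the first step. At later steps it is $\tO(\eta)$, because $\omega_c$ has total $\tO(1)$. Proposition~\ref{prop:sparse} now proves the claim.

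\step{Step 4: switches and absorbers.} For $a\in V^+$, let $\Gamma(a)$ be the set of slots joined to $a$ by a private or label $3$ edge. For $b\in V^-$, define $\Gamma(b)$ in the same way with label $4$. The lines of $x$ show that w.v.h.p.\ all these sets have size at least $n^{0.99}$. Choose $\sqrt n$ random pairs $(u^i,w^i)\in V^-\times V^+$ on distinct vertices. W.v.h.p., for all $a$ and $b$, at least $n^{0.4}$ indices $i$ have $u^i\in\Gamma(a)$ and $w^i\in\Gamma(b)$.

Each $Q\in\cQ$ has a programme. At every slot $v$ where $Q$ has two distinct near colours, choose one, $c_v$, which is fat at $v$, and include $v\to c_v$. Follow these instructions by $\hat c\to c$ for every other colour $c$ of $Q$. By (S1), no two $c_v$ are near. Edges with pairwise near colours share a slot by (S2), so (S3) gives (F1) and (F2). By (S2), all edges of $Q$ with colour $c_v$ contain $v$. Call $Q$ \emph{available} if its programme holds and these other colours all have label $2$. By Lemma~\ref{lem:prog}(i), this has probability $\tOm(1)$.

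Nominate each switch independently with probability $\eta/m$. \emph{Select} a nominated switch if it is available, avoids the vertices of the $u^i$ and $w^i$, and shares no vertex or colour with another nominated switch. Each switch is selected with probability $\tOm(\eta/m)$. By Proposition~\ref{prop:sparse}, the slots of the vertices used so far form a sparse set, as do their $M^*$-partners. Use Claim~\ref{claim:route} to join each $u^i$ to $w^i$ by a route of type I, which we call an \emph{absorber}.

Each absorber, and the interior of each path of length more than $1$ in a selected switch, is a path $u_1w_1u_2w_2\dots u_kw_k$ with $u_j\in V^-$ and $w_j\in V^+$. Here $k$ is odd for absorbers and even for switches. Using routes of type II, join the vertex of $u_j$ to the vertex of $w_{j+1}$ by a directed path, for $1\le j<k$. Together with the edges $w_ju_j$, these form a directed path from $w_1$ to $u_k$. If we instead use the edges $au_1$, $w_ju_{j+1}$ and $w_kb$, for some further slots $a$ and $b$, then the same vertices, together with $a$ and $b$, are covered by two directed paths:
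\begin{equation}\label{eq:link}
\text{from $w_1$ to $u_k$ and from $a$ to $b$ if $k$ is even;}\qquad\text{from $w_1$ to $b$ and from $a$ to $u_k$ if $k$ is odd.}
\end{equation}
So all states of a switch give systems of directed paths with the same ends and the same vertex set. Fix one state for each selected switch. With further routes of type II, join the directed paths of all the absorbers into one directed path $P^*$.

\step{Step 5: long cycles.} Delete the edges of $M$ at all vertices used in Step~4, and add the directed paths constructed there. Add to $Y$ the slots uncovered by $M$, and close it under $M^*$. Then $Y$ is sparse and contains every slot which is now uncovered. Pair the uncovered slots and join each pair by a route of type III. After each route, replace its edges of $M$ by its $W$-steps.

No cycle shorter than $n^{0.9}$ is ever created. Indeed, a new cycle contains a maximal segment of old edges which is not the segment between the two ends of the route. Either this segment joins two slots of the route at distance at least $n^{0.9}$, or it is an old cycle with one edge removed. So we finish with at most $n^{0.1}$ disjoint directed cycles covering $V$.

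\step{Step 6: absorption.} Consider in turn each cycle not containing $P^*$. The directed paths coming from switches have length $\tO(1)$, so the cycle has $\tOm(n^{0.9})$ edges $ab$ outside them. Each such edge has at least $n^{0.4}/2$ unused absorbers with $u^i\in\Gamma(a)$ and $w^i\in\Gamma(b)$. Disallow an absorber for $ab$ if $au^i$ or $w^ib$ has a labelled colour already used in this step. There are at most $2n^{1.1}$ edges with such colours, and each disallows at most one choice. So all but $4n^{0.7}$ of the edges $ab$ still have an absorber. Choose one of these edges uniformly at random, delete it, and use~\eqref{eq:link} to merge the cycle into $P^*$.

The result is a directed Hamilton cycle for every choice of states. It is rainbow. Indeed, each labelled colour is used at most once, and a colour held by $v$ or $\hat v$ is used only at $v$.

In case (i), given $M$, each edge of $M$ is lost with probability $\tO(\eta)$. So~\eqref{eq:M} gives the result; if the construction fails, output any rainbow directed Hamilton cycle. In case (ii), the failure probability is polynomially small and does not affect the bound $\tOm(1)$ on availability. Hence the expected number of switches placed is $\tOm(|\cQ|/m)$.
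\end{proof}

\subsection{Iteration}
\begin{lemma}\label{lem:iterate}
Let $G$ be $\beta$-good of degree $r$, where $\beta\ge2\eps$, and let $n^{1-\rho}\le r'\le r$. Then we can delete $r-r'$ edge-disjoint rainbow directed Hamilton cycles from $G$, leaving a $(\beta-o(1))$-good digraph.
\end{lemma}
\begin{proof}
Repeatedly delete a random cycle given by Lemma~\ref{lem:cycle}(i), stopping if the digraph ceases to be good. Let $s$ be the current degree. For a set $E$ of edges at a slot, applying the lemma also to the complement gives $\PP[H\cap E\ne\emptyset]=|E|/s\pm n^{-\delta}$. So the codegree $d$ of two slots falls by $2d/s\pm2n^{-\delta}$ in expectation. Thus $d/(s(s-1))$ has drift $O(n^{-\delta}/r'^2)$ and increments $O(1/r'^2)$. Since $\rho\ll\delta$, w.v.h.p.\ it changes by $o(1/n)$ in total. Similarly, the size of a colour class divided by $s$ has upward drift $O(n^{-\delta}/r')$ and increments $O(1/r')$, so w.v.h.p.\ it increases by at most $o(1)$.

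The codegree estimate shows that $A_GA_G^T/s^2$ changes by $o(1)$ in norm, so $\lambda(G)/s$ changes by $o(1)$. Hence the process does not stop early, and the final digraph is as required.
\end{proof}

\section{Exact decompositions}\label{sec:exact}
We will arrange for the final leftover to be a regular subgraph of a fixed sparse digraph $X$. The next lemma gives a family of switches which can absorb any such leftover.

\subsection{The absorber}
\begin{lemma}\label{lem:absorber}
Let $G$ be good, of degree $r\ge\eps n$, and put $D:=n^{1-\rho/4}$. Let $X\subseteq G$ be $D$-regular and $D$-bounded, with no edge joining near slots. Let $X_0$ be a regular spanning subgraph of $X$. Then there are a set $A\subseteq E(G)\setminus E(X)$ and a family $\cQ$ of safe switches in $A\cup X$ such that:
\begin{itemize}
\item[(i)] $A$ has maximum degree $\tO(D)$, and each vertex and each colour lies in $\tO(D)$ switches;
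\item[(ii)] for every regular spanning $X'\subseteq X$ of the same degree as $X_0$, the switches have states which partition $A\cup X'$.
\end{itemize}
\end{lemma}
\begin{proof}
We first write $\one_{X'}-\one_{X_0}$ as a sum of hexagons from a fixed family. We then encode this by a system of local choices, and finally realise the system in $G$. In the first two steps, walks alternate between $V^+$ and $V^-$ but need not use edges of $G$. A closed walk is identified with the function on $V^+\times V^-$ which counts its steps from $V^+$ to $V^-$ positively and its other steps negatively.

\step{Step 1: hexagons.} We begin with a fact about hypercubes.
\begin{equation}\label{eq:cube}
\parbox{0.85\textwidth}{Every integer circulation $f$ on a hypercube with $|f|\le\mu$, for an integer $\mu$, is an integer combination of its $4$-cycles with coefficients of absolute value at most $2\mu$.}
\end{equation}
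To see this, let $f_0,f_1$ be the restrictions of $f$ to two opposite facets, identified with each other. Then $g:=f_0+f_1$ is a circulation. By integrality of flows, there is an integer circulation $g_0$ with $\lfloor g/2\rfloor\le g_0\le\lceil g/2\rceil$. Both $g_0$ and $g_1:=g-g_0$ are bounded by $\mu$. Subtract $g_0$ and $g_1$ from $f$ on the respective facets. For each edge $e$ of the first facet, also subtract $(f_0-g_0)(e)$ times the $4$-cycle through $e$ and its copy. What remains is a circulation supported on a matching, so it is zero. Now apply induction to $g_0$ and $g_1$.

Take a hypercube with at least $2n$ and fewer than $4n$ vertices. Map its even vertices onto $V^+$ and its odd vertices onto $V^-$, at most two-to-one, and fix one preimage of each slot. Map each cube edge to a walk of length $3$ between the images of its ends. Choosing greedily, we can ensure that consecutive slots are not near and that each slot is used $\tO(1)$ times.

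For each $e=ab\in X$, with $a\in V^+$, choose a cube walk from the preimage of $b$ to that of $a$. As in~\cite{VB}, go via a uniformly random vertex, correcting the coordinates in order on both legs. Each cube edge is used at most $2D$ times in expectation, so we may assume that each is used at most $3D$ times. Let $C_e$ be the closed walk formed by the step $ab$ and the image of this cube walk. Then
\[\sum_{e\in X'\setminus X_0}C_e-\sum_{e\in X_0\setminus X'}C_e-(\one_{X'}-\one_{X_0})\]
is the image of an integer flow on the cube which is bounded by $3D$. This flow is a circulation, since $X'$ and $X_0$ have the same degrees.

Consider the family consisting of $C_e$ for $e\in X\setminus X_0$, the reverse of $C_e$ for $e\in X_0$, and $6D$ copies of the image of each $4$-cycle of the cube in each direction. By~\eqref{eq:cube}, $\one_{X'}-\one_{X_0}$ is always the sum of a subfamily. The walks have length $O(\log n)$, consecutive slots are not near, and each slot is visited $\tO(D)$ times in total.

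For each walk in the family choose an apex in $V^+$. Join every position of the walk to the apex through one new slot (from $V^+$) or two new slots (from $V^-$). This writes the walk as a sum of oriented hexagons, one for each step. Choose the new slots greedily, so that no two slots of a hexagon are near and each slot lies in $\tO(D)$ hexagons.

Now let each hexagon in the subfamily for $X'$ \emph{take} its three positive sides, and let every other hexagon take its three negative sides. The number of sides taken on a pair $ab$ is then
\begin{equation}\label{eq:count}
\one_{X'}(ab)+\text{a number independent of }X'.
\end{equation}

\step{Step 2: tokens.} A \emph{token} has two ends $a\in V^+$ and $b\in V^-$, and at most three \emph{users}. A user is a hexagon or a \emph{selector}. A selector has at most three tokens, all with the same ends, and takes exactly one of them. Each side of each hexagon is a separate token. For each $e\in X$ create tokens $e,e',e''$ with the ends of $e$, and selectors $\{e,e'\}$ and $\{e',e''\}$. These take $e$ and $e'$ if $e\in X'$, and take $e'$ and $e''$ otherwise.

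Fix a pair $ab$, and consider the hexagon sides on it, together with $e''$ if $ab=e\in X$. Suppose that there are $m$ of these tokens. By~\eqref{eq:count}, the number $m'$ not yet taken does not depend on $X'$. The Bene\v s network~\cite{Ben} gives an acyclic digraph with $O(m\log2m)$ nodes, in- and outdegrees at most $2$, and disjoint sets of $m$ inputs and $m'$ outputs. Inputs are sources, outputs are sinks, and any $m'$ inputs can be joined to the outputs by vertex-disjoint directed paths.

Place our $m$ tokens at the inputs, and place a new token with ends $a,b$ at every other node except the outputs. At each node other than an input, create a selector whose tokens are those at this node and at its in-neighbours. Join the inputs not yet taken to the outputs by disjoint paths. A selector on one of the paths takes the token of its predecessor, and every other selector takes its own token.

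In this way, for each $X'$, every token is taken exactly once, except that the tokens $e\in X\setminus X'$ are not taken. Each slot is an end of $\tO(D)$ tokens.

\step{Step 3: switches.} A \emph{wire} is a safe path of length $L$. The token $e$ is represented by the edge $e$. The token $e'$ is represented by a wire, common to its two users.

For any other token, with ends $a,b$, we choose three edges $ab_1$, $a_1b_2$, $a_2b$, common to all its users. Each user has its own wire between $a_1$ and $b_1$, and its own wire between $a_2$ and $b_2$. For that user, the token is represented by the $a$--$b$ path formed by the three edges and these two wires. For $i=1,2$, the wires between $a_i$ and $b_i$ form an \emph{internal} switch. All the edges just described are distinct, and those outside $X$ form $A$.

Every token is represented by paths of length $1$ modulo $4$. So each selector becomes a switch. Each hexagon also becomes a switch, whose two paths are one side and the other five sides. Let $\cQ$ consist of these and the internal switches.

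Let each user turn on the paths of the tokens it takes, and turn off the others. In each internal switch, turn on the wire of the user which takes the token. Then each wire is on in one of its two switches and off in the other. Each of $ab_1,a_1b_2,a_2b$ is covered only by the user taking the token. This proves (ii).

\step{Step 4: embedding.} A \emph{port} at $v$ is either the set of all edges at $v$ of one fat colour, called the colour of the port, or the set of all edges at $v$ whose colours are not fat, provided there are at least $\eps r/2$ of them. A port \emph{suits} $c$ if it is of the second kind, or if its colour does not clash with $c$ at $v$. By Lemma~\ref{lem:clash}, every colour is suited by some port at $v$. Fix a \emph{standard} port at each slot. We require the following.
\begin{itemize}
\item The edges $ab_1$ and $a_2b$ lie in the standard ports at $a$ and $b$.
\item At each of $b_1,a_1,b_2,a_2$, all wires of the token start in one port, which suits the colour of the common edge there.
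\item At each end of $e\in X$, the wire $e'$ starts in the standard port if this suits $\phi(e)$ or has colour $\phi(e)$. Otherwise it starts in some port which suits $\phi(e)$. This port then also suits the colour of the standard port, as that colour clashes with $\phi(e)$.
\end{itemize}
First choose all the common edges, one at a time, each uniformly from its port or, for $a_1b_2$, from $E(G)$. Fix the ports at their new ends as we go. Then choose the wires one at a time, using Lemma~\ref{lem:paths}. Say that a colour is \emph{present} in a switch if it is the colour of one of its edges or ports fixed so far. Condition each choice on the following, for each of the $O(1)$ switches concerned.
\begin{itemize}
\item The new edges lie outside $X$ and have not been used.
\item The new slots are not near each other or near earlier slots, and have no fat colour near a present colour.
\item No new edge has a colour near a present colour, except for an edge which is chosen from a port of the first kind. The colours of the two end edges of a wire are not near each other.
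\end{itemize}
These conditions exclude $\tO(1)$ slots and $O(1)$ colours. A port of the second kind has less than $r/\log n$ edges of each colour. So by Lemma~\ref{lem:paths}(i), the conditions hold with probability $1-o(1)$, as long as the used edges have maximum degree $\tO(D)$.

Each choice therefore uses a given slot, other than a prescribed end, with probability $\tO(1/n)$. It uses a given colour $c$ with probability $\tO((1+\sum_vd_c(v))/n)$, where the sum is over its prescribed ends. There are $\tO(nD)$ choices, and $\sum_vd_c(v)\le2n$ when we sum over all slots. Apply Proposition~\ref{prop:sparse} to the common edges and then to the wires. In each round every slot is a prescribed end $\tO(D)$ times, so w.v.h.p.\ the degree bound is maintained and (i) holds.

Finally we check safety. The ends of the tokens of one user are pairwise not near, so (S1) holds. In particular, the colours of ports at different slots of a switch are not near. Together with our conditions and the safety of wires, this gives (S2). Inside a wire, (S3) follows from the safety of its corners. At any other slot, either all edges come from one port, or there are two edges, and one comes from a port which suits or has the colour of the other. In both cases (S3) holds, because edges from ports of the second kind avoid all colours near present ones.
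\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Assume $\beta\le1/2$ and put $\eps:=\beta/5$. Repeatedly merge two colours which each have at most $r/4$ edges. This leaves at most $5n$ colours, and subgraphs which are rainbow after merging were rainbow before. Now $G$ is $5\eps$-good.

\step{The reserve.} Delete from $G$ the $\tO(1)$ edges at each slot which join near slots. Apply Lemma~\ref{lem:reg} and then Lemma~\ref{lem:iterate} to obtain a $3\eps$-good subgraph $X$ of degree $D:=n^{1-\rho/4}$. We retain only $X$ from this step. By K\"onig's theorem, $X$ has a regular spanning subgraph $X_0$ of degree $D_0:=D-\lfloor D/\log n\rfloor$. Take $A$ and $\cQ$ from Lemma~\ref{lem:absorber}.

\step{Placing the switches.} We distribute $\cQ$ among $\tO(D)$ flexible cycles, whose fixed edge sets $F$ are disjoint and avoid $A\cup X$. At each stage, by Lemma~\ref{lem:reg}, the unused edges outside $A\cup X$ contain a good digraph of degree $r-\tO(D)$. Apply Lemma~\ref{lem:cycle}(ii) to it, with $G^*:=G$. This places a proportion $\tOm(1/D)$ of the remaining switches, so $\tO(D)$ stages suffice.

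With the states for $X'=X_0$, the flexible cycles become edge-disjoint Hamilton cycles. Their union $U$ is regular and meets $X$ in $X_0$. Hence $G_1:=G-(U\cup X)$ is regular of degree $r-\tO(D)$, and so it is $4\eps$-good.

\step{The bulk.} By Lemma~\ref{lem:iterate}, we can delete edge-disjoint rainbow directed Hamilton cycles from $G_1$ and leave a good digraph $G_2$ of degree $D_1:=n^{1-\rho}$.

\step{Covering the leftover.} Since $D_1=o(D^2/n)$, the digraph $X\cup G_2$ is $2\eps$-good. It stays good while we delete $o(D)$ Hamilton cycles from it. Regard the edges of $G_2$ as switches; each vertex and each colour lies in at most $2D_1$ of them. Repeated use of Lemma~\ref{lem:cycle}(ii) covers $G_2$ by $\tO(D_1)$ edge-disjoint rainbow directed Hamilton cycles in $X\cup G_2$. Delete these, and then delete further such cycles until the degree is $D_0$. What remains is a $D_0$-regular subgraph $X'$ of $X$.

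\step{Absorption.} Give the switches the states which partition $A\cup X'$. The flexible cycles now decompose $(U-X_0)\cup X'$ into rainbow directed Hamilton cycles. Together with the cycles from the previous two steps, they decompose $G$.\qed

\subsection{Proofs of the remaining results}\label{sec:deduce}
\begin{proof}[Proof of Corollary~\ref{cor:array}]
The off-diagonal cells give a colouring of the complete digraph, which has degree $n-1$ and $\lambda=1$. By Theorem~\ref{thm:main}, they decompose into full transversals. Permute the columns so that one of these becomes the diagonal, and apply the theorem again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasi} and Corollary~\ref{cor:Kn}]
Assume $\eta\ll\beta,d_0$. Quasirandomness gives $\mathrm{tr}(A_G-dJ)^4=O(\eta)n^4$, so $\|A_G-dJ\|=O(\eta^{1/4})n$.

Suppose first that $G$ is $2r$-regular. Decompose it into $2$-factors by Petersen's theorem, and fix a cyclic orientation of each. Reverse each $2$-factor independently with probability $1/2$. By Theorem~\ref{thm:conc}(ii), w.v.h.p.\ the adjacency matrix of this $r$-regular orientation differs from $A_G/2$ by $o(n)$ in norm. So Theorem~\ref{thm:main} applies. Corollary~\ref{cor:Kn} is the case of $K_n$, with a perfect matching deleted if $n$ is even.

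In general, orient the edges independently at random. W.v.h.p.\ all in- and outdegrees are $(d/2\pm\eta)n$, and the adjacency matrix differs from $dJ/2$ by $O(\eta^{1/4})n$ in norm. Lemma~\ref{lem:reg}, with $1/4$ in place of $\beta$, gives a regular spanning subdigraph of degree $(d/2-O(\eta))n$. Its second singular value is $O(\eta^{1/4})n$, so Theorem~\ref{thm:main} applies to it.
\end{proof}

\section{Concluding remarks}
\subsection{The error term}
Our proof needs $\beta$ to be fixed, and so gives no explicit second order term. Some error term is necessary. In~\cite{CCHMP} there are $n$-bounded arrays whose transversals all miss $\Omega(\sqrt n)$ rows. Padding them as in~\cite{PS} gives $(n-\Omega(\sqrt n))$-bounded arrays with no full transversal. It would be interesting to know whether Corollary~\ref{cor:array} holds with a bound of $n-O(\sqrt n)$.

\subsection{Other spanning structures}
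We have not treated the results of~\cite{KKKO} on $F$-factors for general $F$. In a directed Hamilton cycle each slot meets one edge, so reserving colours for stars is a bipartite matching problem. For a general $F$ this reduction is not available, and we leave open which local condition is needed there.

\end{document}
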